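\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Par}[Th]{}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\fa{\mathfrak a}
\newcommand\ft{\mathfrak t}
\newcommand\fk{\mathfrak k}
\newcommand\U{\mathfrak U}
\newcommand\bG{\mathbf G}
\newcommand\bH{\mathbf H}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\ints{\mathbb Z}
\newcommand\reals{\mathbb R}
\newcommand\cplxs{\mathbb C}
\newcommand\vphi{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\Dual[2]{\langle #1,#2\rangle}
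\DeclareMathOperator\str{str}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rad{rad}
\DeclareMathOperator\reg{reg}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Kac{Kac}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\GL{GL}

\begin{document}

\title[The Plancherel formula for Lie supergroups]{The Plancherel formula for real reductive Lie~supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Harish-Chandra's Plancherel formula to real reductive Lie supergroups of basic classical type. The value at the identity of a $K$-finite element of the convolution algebra is recovered from supercharacters. The density is the Plancherel measure of the underlying group divided by the product of the positive isotropic roots, and an explicit analytic continuation across its poles accounts for the atypical spectrum. The formula requires the central character to be non-resonant. This is automatic for complex supergroups and for the general linear supergroups over $\reals$ and $\mathbb H$. It holds for almost every central character of the simply connected real forms, except for one form of $F(4)$. It cannot be omitted: for linear supergroups such as $\mathrm U(p,q|r,s)$, supercharacters do not determine the value at the identity.
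\end{abstract}

\maketitle

\section{Introduction}

Harish-Chandra's Plancherel formula \cite{HC} expresses the value at the identity of a test function on a real reductive group $G_0$ as an integral of characters, $\vphi(1)=\int\theta_\sigma(\vphi)\,d\mu(\sigma)$. For a Lie supergroup $G$, Alldridge \cite{Ald11} introduced the convolution algebra of smooth densities as a tool for infinite-dimensional representation theory. He proved a Dixmier--Malliavin theorem for it, and later a Casselman--Wallach theorem \cite{Ald17}. Thus Harish-Chandra supermodules have supercharacters, and one may ask for a Plancherel formula.

There is no abstract theorem which guarantees that such a formula exists. The regular representation carries no invariant positive inner product, and unitary representations do not suffice to decompose it. Inversion formulas are known for supergroups of Heisenberg type \cite{AHL,AHW,GM} and for hyperbolic superspaces \cite{Zir,AP}. For reductive supergroups, physicists have analysed the regular representation of $\GL(1|1)$ and of other supergroups of type I, see \cite{SS,MQS}. There are also substitutes for the formal degree: the modified dimension of finite-dimensional modules \cite{GKP}, and the formal superdimension of relative holomorphic discrete series supermodules, see \cite{Sch}. To our knowledge, no Plancherel formula was known for $\GL(m|n,\reals)$, $\mathrm{SU}(2,2|N)$, or $\mathrm{OSp}(p,q|2n,\reals)$ in general.

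We prove such a formula (Theorem \ref{th:main}). To each tempered representation $\sigma$ of $G_0$ we attach a supermodule, with normalised supercharacter $\Theta_\sigma$. Let $T$ be the central element whose Harish-Chandra image is the product of the positive isotropic roots. Then, up to a non-zero constant,
\[
	f(1)=\int\Theta_\sigma(T^{-1}f)\,d\mu(\sigma)\ .
\]
The integrand has poles at the atypical parameters, and the substance of the theorem is the rule by which they are to be crossed. We decompose $1/T$ into partial fractions, move the poles far away, and bring them back by analytic continuation. The residues which this produces cannot be ignored. Already for a form of $\GL(1|1)$, they add up to the trivial representation (Remark \ref{rem:gl11}), as on Zirnbauer's hyperbolic superplane \cite{Zir}. For the general linear supergroups, the rule gives an absolutely convergent integral of supercharacters of Kac modules (Corollary \ref{cor:gl}).

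The theorem assumes that the central character is \emph{non-resonant}. Complex supergroups have no resonances. For the simply connected real forms of $\mathfrak{gl}(m|n)$, $\mathfrak{sl}(m|n)$ with $m\neq n$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$ with $\alpha$ real, $G(3)$, and $F(4)$, almost every central character is non-resonant, with the exception of one form of $F(4)$ (Proposition \ref{prop:forms}). On the other hand, linear groups with discrete series admit no Plancherel formula in terms of their own supercharacters (Proposition \ref{prop:fail}). For them, one has to use representations of the universal cover.

The proof has an analytic and an algebraic half. The first is a theorem on the Plancherel measure of $G_0$: the resolvent of a linear function of the infinitesimal character has poles only at resonances (Proposition \ref{prop:poles}). The second writes $\Theta_\sigma$ as a differential operator applied to $\theta_\sigma$, and reduces this operator to scalar difference operators by means of a flatness theorem of Ginzburg \cite{Gin}. The construction of the supermodules is suggested by Gorelik's equivalence for typical central characters \cite{Gor02}. The partial fractions come from the Kac--Wakimoto--Gorelik denominator identity, and the contour shifts are in the style of \cite{HO,BS}. The formula determines all atypical terms as residues, but we do not classify those which survive after cancellation.

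\section{The Plancherel formula}

\subsection{Convolution algebras}

\begin{Par}\label{par:roots}
Let $\g$ be a direct sum of a complex reductive Lie algebra and of superalgebras from the list
\begin{equation}\label{eq:list}
	\mathfrak{gl}(m|n),\quad\mathfrak{sl}(m|n)\ (m\neq n),\quad\mathfrak{osp}(m|2n),\quad D(2,1;\alpha)\ (\alpha\in\reals),\quad G(3),\quad F(4).
\end{equation}
Let $\bG$ be a connected complex reductive group with Lie algebra $\g_0$ and simply connected derived group, to which the adjoint action on $\g$ integrates. Let $\bH$ be a maximal torus, $\Lambda\subset\h^*$ its character lattice, $\h_\reals^*=\reals\Lambda$, and $W$ the Weyl group. We fix a non-degenerate even invariant supersymmetric form on $\g$ which is real on $\Lambda$. We regard $S(\h)$ as the polynomials on $\h^*$. For a root $\beta$, let $h_\beta\in\h$ be the function $\lambda\mapsto(\lambda,\beta)$.

We identify $R=S(\h)^W$ with the centre of $\U(\g_0)$. The Harish-Chandra map $z\mapsto\hat z$ identifies the centre $Z(\g)$ of $\U(\g)$ with the set of $p\in R$ such that $p(\lambda+t\beta)=p(\lambda)$ whenever $\beta$ is an isotropic root and $(\lambda,\beta)=0$ \cite{Ser,Gor04}. The Casimir element $\Omega$ is normalised by $\hat\Omega(\lambda)=(\lambda,\lambda)$.

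Choose positive roots $\Delta_0^+$, $\Delta_1^+$, with half-sums $\rho_0$, $\rho_1$, and let $\rho=\rho_0-\rho_1$ and $N=\#\Delta_1^+$. Let $\gamma_1,\dotsc,\gamma_l$ be the non-isotropic roots in $\Delta_1^+$. They occur only for $\mathfrak{osp}(2m+1|2n)$ and $G(3)$, and $W$ permutes them up to sign. Put
\[
	D_i=\prod_{\alpha\in\Delta_i^+}(e^{\alpha/2}-e^{-\alpha/2})\ ,\quad\varpi=\prod_{\alpha\in\Delta_0^+}h_\alpha\ ,\quad\varpi'=\frac\varpi{\prod_jh_{\gamma_j}}\ ,\quad T=\prod_{\substack{\beta\in\Delta_1^+\\(\beta,\beta)=0}}h_\beta\ .
\]
Then $T\in R$. The group $W$ acts on $D_1$ and on $\prod_jh_{\gamma_j}$ by the same character $\eta$, and on the polynomial $\varpi'$ by $\sgn'=\eta\cdot\sgn$.

The coset $\Lambda'=\Lambda+\rho_1$ is stable under $W$ and under $-1$. The half-sum of the positive isotropic roots is integral on the coroots. Hence we may fix
\[
	s_0=c+\tfrac12(\gamma_1+\dotsm+\gamma_l)\in\Lambda'\ ,
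\]
where $c\in\h_\reals^*$ is $W$-invariant. The character $\eta$ is trivial on the stabiliser $W_0$ of $s_0$.
\end{Par}

\begin{Par}
Let $G_0\to\bG$ be a homomorphism of Lie groups with discrete central kernel $Z$, whose image is open in a real form of $\bG$. Let $K\subset G_0$ be the preimage of a maximal compact subgroup of the image. The pair $(\g,G_0)$ defines a Lie supergroup $G$ in the \emph{cs} sense \cite{Ald17}; no real structure on $\g_1$ will be needed.

Fix a unitary character $\omega$ of $Z$. Let $\cH_0$ be the convolution algebra of the smooth, left and right $K$-finite functions on $G_0$ which transform by $\omega^{-1}$ under $Z$ and have compact support modulo $Z$. It is stable under the algebra $\cD(\bG)$ of algebraic differential operators. By \cite[\S2]{Ald17}, the corresponding algebra of densities on $G$ is
\[
	\cH=\U(\g)\otimes_{\U(\g_0)}\cH_0=\Xi\otimes\cH_0\ ,
\]
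where $\Xi\subset\U(\g)$ is the image of $\bigwedge\g_1$ under supersymmetrisation. It acts by operators of finite rank on every Harish-Chandra $(\g,K)$-module on which $Z$ acts by $\omega$.

Let $E:\U(\g)=\Xi\otimes\U(\g_0)\to\U(\g_0)$ be the coefficient of the top exterior power. The quotient of $f\in\cH$ by the Haar density has at the identity the value $\delta(f)$, where
\[
	\delta(u\vphi)=(E(u)\vphi)(1)\quad\text{for }u\in\U(\g)\,,\ \vphi\in\cH_0\ .
\]
Since $G$ is unimodular, $\delta$ vanishes on $[\g,\cH]$. By the Poincar\'e--Birkhoff--Witt theorem, every distribution supported at the identity has the form $f\mapsto\delta(uf)$ for a unique $u\in\U(\g)$.
\end{Par}

\begin{Par}\label{par:hc}
We use the Plancherel theorem for $G_0$ in the following form; see \cite{HC}, and \cite{HW1,HW2} for infinite $Z$. For $\vphi$ in the Schwartz space relative to $\omega$,
\[
	\vphi(1)=\int\theta_\sigma(\vphi)\,d\mu(\sigma)\ .
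\]
The measure is carried by countably many \emph{series}. A series belongs to a Cartan subalgebra $\ft\oplus\fa$, with $\ft\subset\fk$ and $\fa$ split. It consists of representations $\sigma=\sigma_\nu$, $\nu\in i\fa^*$, induced from a relative discrete series representation of a Levi subgroup. An inner automorphism identifies $\h_\reals$ with $i\ft\oplus\fa$, and the infinitesimal character is $\lambda_\sigma=\lambda_\ft+\nu$, with $\lambda_\ft\in(i\ft)^*$ fixed. On the series,
\begin{equation}\label{eq:density}
	d\mu=\mathrm{const}\cdot\varpi(\lambda_\sigma)\prod_\alpha\frac{\sin\pi\nu(\alpha^\vee)}{\cos\pi\nu(\alpha^\vee)-\eps_\alpha}\,d\nu\ ,\quad\eps_\alpha\in[-1,1]\ .
\end{equation}
Here $\alpha$ runs over the positive real roots, that is, those with $\alpha^\vee\in\fa$. For $\vphi\in\cH_0$, the function $\theta_\sigma(\vphi)$ vanishes on all but finitely many series. It is entire in $\nu$, and rapidly decreasing when $\re\nu$ is bounded.
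\end{Par}

\begin{Def}
The character $\omega$ is \emph{resonant} if there are a series and an isotropic root $\beta$ such that $h_\beta\in i\ft$ and $(\lambda_\ft,\beta)\in(\Lambda',\beta)$.
\end{Def}

\subsection{Standard supermodules}

Let $L_0(\nu)$ be the simple $\bG$-module with dominant regular infinitesimal character $\nu\in\Lambda+\rho_0$. A statement holds for \emph{generic} $\nu$ if it holds for all such $\nu$ outside the zero set of a non-zero polynomial. Let $L(\lambda)$ be the simple $\g$-module with an even highest weight vector of weight $\lambda-\rho$. If it is finite-dimensional and $T(\lambda)\neq0$, then by \cite{Kac} it is projective among $(\g,\bG)$-modules, and its supercharacter is
\begin{equation}\label{eq:kac}
	\frac{D_1}{D_0}\sum_{w\in W}\sgn'(w)e^{w\lambda}\ .
\end{equation}

\begin{Par}\label{par:bimod}
For a finite-dimensional $\bG$-module $F$, consider the $\bG$-equivariant $(\U(\g),\U(\g_0))$-bimodule
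\[
	B=\U(\g)\otimes_{\U(\g_0)}(F\otimes\U(\g_0))\ .
\]
It is free of finite rank on the right, and $B\otimes_{\U(\g_0)}L_0(\nu)$ is the module induced from $F\otimes L_0(\nu)$. Up to parity, its composition factors are among the $L(\nu+s)$, where $s$ runs over a finite $W$-stable set $\Sigma\subset\Lambda'$ independent of $\nu$. For generic $\nu$, it is therefore semisimple. Its supercharacter is $(-1)^ND_1^2\ch F\ch L_0(\nu)$. So by \eqref{eq:kac}, the signed multiplicity of $L(\nu+s)$ is the coefficient $n_s$ of $e^s$ in $(-1)^ND_1\ch F$. We have $n_{ws}=\eta(w)n_s$. Since $D_1\sum_w\eta(w)e^{-ws_0}$ is a non-zero $W$-invariant, we can choose $F$ such that $n=n_{s_0}\neq0$.

The generic $L_0(\nu)$ separate the elements of $\U(\g_0)$. Hence
\begin{equation}\label{eq:charpoly}
	\prod\nolimits_{s\in\Sigma}\bigl(z-\hat z(\cdot+s)\bigr)=0\quad\text{on }B\ ,\text{ for all }z\in Z(\g)\ .
\end{equation}
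Here the coefficients of the polynomial lie in $R$ and act on the right. For $z=\Omega$, the roots $\hat\Omega(\cdot+s)$ are distinct. So the orbit $Ws_0$ defines a direct summand of $B\otimes_R\Frac R$. Let $R'=S(\h)^{W_0}$. Its fraction field is generated over $\Frac R$ by $\hat\Omega(\cdot+s_0)$, so it acts on the summand, this generator acting as $\Omega$.

Let $\cB$ be the $R'$-span of the image of $B$ in this summand. It is an equivariant bimodule, finitely generated over $\U(\g_0)$, on which $R'$ acts by endomorphisms. It becomes a direct summand of $B$ when a suitable non-zero element of $R$ is inverted. Thus for generic $\nu$, the groups $\Tor_i(\cB,L_0(\nu))$ vanish for $i>0$, and $\cB\otimes_{\U(\g_0)}L_0(\nu)$ is the sum of the components of type $L(\nu+ws_0)$ of the induced module. On such a component, $a\in R'$ acts by $(wa)(\nu)$. In particular, any $z\in Z(\g)$ acts on $\cB$ as $\hat z(\cdot+s_0)$.
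\end{Par}

\begin{Def}
Let $\sigma$ be a Harish-Chandra module of $G_0$ with infinitesimal character $\lambda_\sigma$. The \emph{standard supermodule} $V_\sigma$ is the sum of the $\Tor_i^{\U(\g_0)}(\cB,\sigma)$, with parity shifted by $i$. It is a Harish-Chandra $(\g,K)$-module with a commuting action of $R'$. We put
\[
	\Theta_\sigma(a,f)=n^{-1}\str_{V_\sigma}(af)\quad\text{for }a\in R'\,,\ f\in\cH\ .
\]
If the denominator of $m\in\Frac R$ has no zero on $\lambda_\sigma+Ws_0$, then $m(\cdot+s_0)$ acts on $V_\sigma$, and we write $\Theta_\sigma(mf)=\Theta_\sigma(m(\cdot+s_0),f)$. If all odd roots are isotropic, then $R'=R$, and this is simply $m(\lambda_\sigma+s_0)\,\Theta_\sigma(f)$.
\end{Def}

\begin{Lem}\label{lem:pf}
There are linearly independent, mutually orthogonal isotropic roots $\beta_1,\dotsc,\beta_k$, and a polynomial $b$ invariant under translation by these roots, such that
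\[
	\frac{\varpi'}T=\sum_{w\in W}\sgn'(w)\,w\Bigl(\frac b{h_{\beta_1}\dotsm h_{\beta_k}}\Bigr)\ .
\]
\end{Lem}

\begin{proof}
Up to sign, the left hand side does not depend on the positive system. Choose one whose simple roots contain a maximal isotropic set $\{\beta_i\}$. By the denominator identity \cite[Theorem KWG]{GKMP}, $D_0/D_1$ is a constant multiple of
\[
	\sum\nolimits_w\sgn'(w)\,w\Bigl(e^\rho\prod\nolimits_i(1-e^{-\beta_i})^{-1}\Bigr)\ .
\]
Substitute $e^{t(\lambda,\alpha)}$ for $e^\alpha$, and compare the coefficients of $t^{\#\Delta_0^+-N}$. This gives the formula, with $b$ a polynomial in $(\lambda,\rho)$ and the $(\lambda,\beta_i)$. It is translation invariant because $(\rho,\beta_i)=0$.
\end{proof}

For $\mathfrak{gl}(n|n)$, the lemma is Cauchy's determinant formula, with $b=\pm1$. We fix any data as in the lemma; in particular, the signs of the $\beta_i$ are at our disposal.

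\begin{Def}
For $\zeta\in\cplxs^k$, let
\[
	q_\zeta=\frac b{\prod_i(h_{\beta_i}+\zeta_i)}\quad\text{and}\quad m_\zeta=\frac1{\varpi'}\sum_{w\in W}\sgn'(w)\,wq_\zeta\ .
\]
Then $m_\zeta\in\Frac R$ has the denominator $\prod_{w,i}(h_{w\beta_i}+\zeta_i)$, and $m_0=1/T$.

Let $I(\zeta)$ be holomorphic when all $\re\zeta_i$ are large. We call $I$ \emph{regularisable} if the following steps can be carried out. For $\re\zeta_2,\dotsc,\re\zeta_k$ large, $I$ continues meromorphically to $\re\zeta_1>-1$, without a pole at $\zeta_1=0$. The function $I(0,\zeta_2,\dotsc,\zeta_k)$ has the same property with respect to $\zeta_2$, and so on. The final value at $\zeta=0$ is denoted by $\reg I$.
\end{Def}

\begin{Th}\label{th:main}
There is a constant $C\neq0$, independent of $G_0$ and $\omega$, with the following property. Let $\omega$ be non-resonant and $f\in\cH$. Then the integral
\[
	I_f(\zeta)=\int\Theta_\sigma(m_\zeta f)\,d\mu(\sigma)
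\]
converges absolutely when all $\re\zeta_i$ are large, it is regularisable, and
\[
	\delta(f)=C\cdot\reg I_f\ .
\]
\end{Th}

The proof occupies the next two subsections.

\subsection{Difference operators and the Plancherel measure}

\begin{Par}\label{par:diff}
The algebra $\cD=\cD(\bH)$ is generated by $S(\h)$ and the $e^s$, $s\in\Lambda$. It acts on the coefficients of formal sums $\sum q(\lambda)e^\lambda$. In this way it acts on functions $q$ on $\h^*$: polynomials act by multiplication, and $(e^sq)(\lambda)=q(\lambda-s)$. We put $\cD'=\cD e^{\rho_1}$.

Let $\cN=\cD(\bG)/\cD(\bG)\ad\g_0$. The radial part of $P\in\cD(\bG)^\bG$ is defined by
\begin{equation}\label{eq:rad}
	D_0\cdot(P\psi)|_\bH=\rad(P)(D_0\cdot\psi|_\bH)
\end{equation}
for class functions $\psi$. By theorems of Harish-Chandra, Wallach, and Levasseur--Stafford, it induces an isomorphism $\cN^\bG\cong\cD^W$. By a theorem of Ginzburg, $\cN$ is flat as a right $\cD^W$-module. Both facts are stated in \cite[\S1]{Gin} for simply connected semisimple groups, and they extend at once to products with a torus. Our $\bG$ is the quotient of such a product by a finite central subgroup which embeds in the torus. On taking invariants of this subgroup, both facts descend, since the ring $\cD^W$ of the product is free over that of $\bG$.

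As $W$ acts freely where $\varpi\neq0$, there are $g_i,g_i'\in S(\h)$ and $d\geq0$ such that
\begin{equation}\label{eq:galois}
	\sum\nolimits_ig_ig_i'=\varpi^d\quad\text{and}\quad\sum\nolimits_i(wg_i)g_i'=0\quad\text{for }w\neq1\ .
\end{equation}
\end{Par}

\begin{Par}\label{par:tame}
Let $\cA_r$ be the space of holomorphic functions of polynomial growth on the tube $|\re\lambda|<r$, and $\cA_\infty=\bigcap_r\cA_r$. For $\vphi\in\cH_0$, $r$ large, and $q\in\cA_r$, put
\[
	\Dual\vphi q=\int\theta_\sigma(\vphi)\,\frac{\sum_w\sgn(w)q(w\lambda_\sigma)}{\varpi(\lambda_\sigma)}\,d\mu(\sigma)\ .
\]
If $q$ is a polynomial, then $\Dual\vphi q=(z\vphi)(1)$, where $z=\varpi^{-1}\sum_w\sgn(w)wq\in R$.

A functional $\ell$ on $\cA_r$ is \emph{tame} if, for some $r_0<r$ and every $j$, it is bounded by a multiple of $\sup_{|\re\lambda|<r_0}(1+|\lambda|)^{-j}|q(\lambda)|$. For example, $\Dual\vphi\cdot$ is tame. A tame functional which vanishes on the exponentials $e_X(\lambda)=e^{\lambda(X)}$, $X\in\h_\reals$, is zero. Indeed, in these norms, $q$ is the limit of its products with Gaussians. By Laplace inversion, each such product is an integral of the $e_X$ against a function which is $O(e^{-r_1|X|})$ for some $r_1>r_0$.
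\end{Par}

\begin{Lem}\label{lem:adjoint}
Let $P\in\cD(\bG)^\bG$ have the transpose $P^t$, and let $\vphi\in\cH_0$. For $r$ large,
\[
	\Dual{P^t\vphi}q=\Dual\vphi{\rad(P)q}\quad\text{for all }q\in\cA_r\ .
\]
\end{Lem}

\begin{proof}
For polynomial $q$, this is an algebraic identity between distributions supported at $1$, so it can be checked on the compact form of $\bG$. There, by Weyl's character and dimension formulas, $\Dual\cdot q$ is a constant multiple of the series $\sum_\nu Q(\nu)\ch L_0(\nu)$, where $Q=\sum_w\sgn(w)wq$. By \eqref{eq:rad}, applying $P$ replaces $Q$ by $\rad(P)Q$, as required.

For the general case, let $\mathcal L$ be the sum of the squares of an orthonormal basis of the Lie algebra of $G_0$, for the inner product given by the Cartan involution. Let $\vphi_t=e^{t\mathcal L}\vphi$. This function has the same $K$-types as $\vphi$. Together with its derivatives, it decays faster than any exponential. Hence the identity holds for $\vphi_t$ and polynomial $q$.

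Since $P$ is algebraic, there are a finite-dimensional $\bG$-module $F'$ and an element $A\in\End(F')\otimes\U(\g_0)$ such that
\[
	\theta_\sigma(P^t\vphi_t)=\tr_{F'\otimes\sigma}\bigl(Ae^{t\mathcal L}\vphi\bigr)\ .
\]
On the finitely many relevant $K$-types of $F'\otimes\sigma_\nu$, $\mathcal L$ is a matrix depending polynomially on $\nu$. It differs from a Casimir element of $\g_0$ by one of $\fk$. So its eigenvalues are $-|\nu|^2+O(1+|\nu|)$ on $i\fa^*$, by \cite{Kos}. Triangularising, we find
\[
	\|e^{t\mathcal L}\|\leq\mathrm{const}\cdot(1+|\nu|)^je^{-t|\nu|^2/2}\quad\text{for some $j$ and all }0\leq t\leq1\ .
\]
The same bound holds on $\sigma_\nu$. For $t>0$, both $\Dual{P^t\vphi_t}{e_X}$ and $\Dual{\vphi_t}{\rad(P)e_X}$ are therefore entire in $X\in\h$. They have the same Taylor series at $0$, so they agree. For $X\in\h_\reals$, we let $t\to0$ by dominated convergence. Since both sides of the asserted identity are tame, it follows from \ref{par:tame}.
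\end{proof}

\begin{Prop}\label{prop:poles}
Let $\omega$ be non-resonant, $\beta$ an isotropic root, $t\in(\Lambda',\beta)$, and $\vphi\in\cH_0$. For $r$ large and $q\in\cA_r$, the function
\[
	J(\zeta)=\Bigl\langle\vphi,\frac q{h_\beta+\zeta}\Bigr\rangle\ ,\quad\re\zeta\gg0\ ,
\]
continues meromorphically to $\re\zeta>t-1$, and it is holomorphic at $t$.
\end{Prop}

\begin{proof}
Write $X=h_\beta$. We first construct the continuation. On each of the finitely many series which contribute, move the contour to $\xi+i\fa^*$, with $\xi\in\fa^*$ small and generic. Then write out the sum over $W$, absorbing $w$ into the identification of $\h_\reals$ with $i\ft\oplus\fa$. This exhibits $J$ as a finite sum of terms
\begin{equation}\label{eq:term}
	\int_{\xi+i\fa^*}\frac{g(\nu)q(\lambda)}{\lambda(X)+\zeta}\,d\nu\ ,\quad\lambda=\lambda_\ft+\nu\ .
\end{equation}
By \eqref{eq:density}, on any tube, $g$ is a rapidly decreasing holomorphic function divided by a product of real affine forms $\nu(\alpha^\vee)-\mathrm{const}$, the $\alpha$ being real roots.

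We argue by induction on the dimension, allowing arbitrary real affine forms and powers of $\lambda(X)+\zeta$ in the denominator. If $\lambda(X)$ is constant on the contour, the integral is rational in $\zeta$. Otherwise, move $\xi$ along a generic path until $\re\lambda(X)>1-t$. The new integral is holomorphic for $\re\zeta>t-1$. Each polar hyperplane crossed contributes a residue, which is a sum of integrals of the same kind in lower dimension. This proves the continuation. The real parts of all contours stay bounded, so the polar part $\ell_{\varphi,t}(q)$ of $J$ at $t$ is a finite vector of tame functionals. By \ref{par:tame}, it suffices to show that it vanishes on $\cA_\infty$.

Next, we locate the support of $\ell_{\vphi,t}$. Suppose that the term \eqref{eq:term} has a pole at $t$ for some $q$, and let $X_\fa$ be the component of $X$ in $\fa$. Then:
\begin{enumerate}
	\item $X_\fa\neq0$. Otherwise the only pole is at $-\lambda_\ft(X)$, which differs from $t$ by non-resonance.
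	\item $X_\fa$ lies in the span of the real coroots. Otherwise $\re\lambda(X)$ can be increased at will without crossing a pole of $g$.
	\item $\lambda_\ft(X)+t\leq0$. Otherwise the integral itself is holomorphic up to and including $t$, since $\xi$ may be taken arbitrarily small.
\end{enumerate}
The polar part of this term vanishes on $p\cA_\infty$ if the polynomial $p$ vanishes on $\lambda_\ft+\fa_\cplxs^*$. It also does so if $p$ is a high power of $h_\beta+t=(h_\beta+\zeta)-(\zeta-t)$. So it is annihilated by a power of the ideal of the affine subspace
\[
	L=\{\lambda\in\lambda_\ft+\fa_\cplxs^*\mid\lambda(X)=-t\}\ .
\]
By (3), $\re\lambda(X_\fa)\geq0$ on $L$.

Let $\mathcal C\subset\h_\reals^*$ be an open Weyl chamber whose positive roots satisfy $\alpha(X)\leq0$. For a real root, $\alpha(X_\fa)=\alpha(X)$. So by (1) and (2), $-X_\fa$ is a non-zero dominant vector in the span of the real coroots. It is thus a non-negative combination of the positive ones, and $\re\lambda(X_\fa)<0$ whenever $\re\lambda\in\mathcal C$. We conclude:
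\begin{itemize}
	\item[$(*)$] For all $\vphi\in\cH_0$ and $t\in(\Lambda',\beta)$, the annihilator of $\ell_{\vphi,t}$ in $S(\h)$ has no zero whose real part lies in $\mathcal C$.
\end{itemize}

Finally, we translate the support into $\mathcal C$. Assume $\ell_{\vphi,t}\neq0$. Its annihilator then has a zero $\lambda_0$. Choose $s\in\Lambda$ with $\re\lambda_0+s\in\mathcal C$. Choose $P_i\in\cD(\bG)^\bG$ with $\rad(P_i)=\sum_we^{-ws}(wg_i)$. By \eqref{eq:galois}, $\sum_i\rad(P_i)g_i'=e^{-s}\varpi^d$. Lemma \ref{lem:adjoint} gives
\[
	\Bigl\langle\vphi,\frac{(\varpi^dq)(\cdot+s)}{h_\beta+(s,\beta)+\zeta}\Bigr\rangle=\sum\nolimits_i\Bigl\langle P_i^t\vphi,\frac{g_i'q}{h_\beta+\zeta}\Bigr\rangle\ .
\]
Take polar parts at $t'=t-(s,\beta)$. By $(*)$, some polynomial $p$ with $p(\lambda_0+s)\neq0$ annihilates all the $\ell_{P_i^t\vphi,t'}$. Hence $(\varpi^dp)(\cdot+s)$ annihilates $\ell_{\vphi,t}$. It does not vanish at $\lambda_0$, a contradiction.
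\end{proof}

\begin{Par}\label{par:adm}
For an isotropic root $\beta$, let $\mathcal J_\beta=\cD'h_\beta+\cD'(1-e^\beta)$. An operator $\sum_sp_se^s\in\cD'$ lies in $\mathcal J_\beta$ if and only if
\begin{equation}\label{eq:string}
	h_\beta-(s,\beta)\quad\text{divides}\quad\sum\nolimits_{j\in\ints}p_{s+j\beta}\quad\text{for every }s\in\Lambda'\ .
\end{equation}
We call an operator \emph{admissible} if it lies in every $\mathcal J_\beta$. For example, $D_1$ is admissible. If $Y$ is admissible and $z\in Z(\g)$, then so is $Y\hat z$, because $h_\beta$ commutes with $e^\beta$ and divides $\hat z-\hat z(\cdot-\beta)$.
\end{Par}

\begin{Cor}\label{cor:scalar}
Let $Y\in\cD'$ be admissible. Then $Yq_0$ is a polynomial. If $\omega$ is non-resonant and $\vphi\in\cH_0$, then $\Dual\vphi{Yq_\zeta}$ is regularisable, with the value $\Dual\vphi{Yq_0}$.
\end{Cor}

\begin{proof}
The function $q_\zeta$ is invariant under translation by the $\beta_i$. So we may collect the terms of $Y$ according to the cosets of $\sum_i\ints\beta_i$. By \eqref{eq:string}, the sum of the coefficients over the coset of $s$ is divisible by each $h_{\beta_i}-(s,\beta_i)$, and hence by their product. Thus $Yq_\zeta$ is a finite sum of terms
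\[
	p\cdot\prod_{i=1}^k\Bigl(1-\frac{\zeta_i}{h_{\beta_i}+t_i+\zeta_i}\Bigr)\ ,\quad p\in S(\h)\ ,\ t_i\in(\Lambda',\beta_i)\ .
\]
If $\re\zeta_2,\dotsc,\re\zeta_k$ are large, the factors with $i\geq2$ lie in $\cA_r$ for large $r$. By Proposition \ref{prop:poles}, continuation to $\zeta_1=0$ is possible, and it has the effect of deleting the first factor. Now repeat the argument.
\end{proof}

\subsection{From characters to supercharacters}

\begin{Par}\label{par:M}
Let $M=(\Xi^*\otimes\cN)^\bG$. An element $\tau\in M$ sends an invariant distribution $\theta$ on $G_0$ to the functional $x\vphi\mapsto(\tau(x)\theta)(\vphi)$ on $\cH=\Xi\otimes\cH_0$. After choosing a representative of $\tau$, we write this as $f\mapsto\theta(\tau^tf)$, where $\tau^t:\cH\to\cH_0$ is a differential operator.

The right $\cD^W$-module $M$ is a direct summand of $\Xi^*\otimes\cN$, so it is flat. It is finitely generated, by Hilbert's theorem applied to the associated graded module. Since $\cD^W$ is Noetherian, $M$ is projective. Hence there are finitely many $\kappa_j\in M$ and $\cD^W$-linear maps $\kappa_j^*:M\to\cD^W$ such that
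\begin{equation}\label{eq:dualbasis}
	\tau=\sum\nolimits_j\kappa_j\cdot\kappa_j^*(\tau)\quad\text{for all }\tau\in M\ .
\end{equation}

Let $\cD_{\mathrm{reg}}=\cD[D_0^{-2}]$ and $\cD'_{\mathrm{reg}}=\cD_{\mathrm{reg}}e^{\rho_1}$. Equation \eqref{eq:rad} defines $\rad(\tau)\in(\Xi^*)^\bH\otimes\cD_{\mathrm{reg}}$. The regular semisimple set of $\bG$ is the quotient of $\bG/\bH\times\bH_{\mathrm{reg}}$ by $W$, and $W$ acts freely on $\bH_{\mathrm{reg}}$. So $\rad$ induces an isomorphism
\[
	M\otimes_{\cD^W}\cD_{\mathrm{reg}}\cong(\Xi^*)^\bH\otimes\cD_{\mathrm{reg}}\ .
\]
It follows that $\rad$ is injective on the projective module $M$. It also follows that $\kappa_j^*(\tau)$ is obtained from $\rad(\tau)$ by left multiplication with a fixed row vector over $\cD_{\mathrm{reg}}$.
\end{Par}

\begin{Lem}\label{lem:transfer}
For $a\in R'$, there is $\tau_a\in M$ such that $\Theta_\sigma(a,f)=\theta_\sigma(\tau_a^tf)$ for all $\sigma$ and $f$. The element $\tau_a$ does not depend on $G_0$ or $\omega$.
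\end{Lem}

\begin{proof}
The algebra $\U(\g_0)$ has finite global dimension, and $\bG$ is reductive. So $\cB$ has a finite equivariant resolution $\mathcal P_\bullet$ by direct summands of right modules $F_i\otimes\U(\g_0)$, where the $F_i$ are finite-dimensional graded $\bG$-modules. Lift the map $\Xi\otimes\cB\to\cB$, $x\otimes v\mapsto axv$, to an equivariant chain map. Extending by zero on complements, we obtain equivariant linear maps $A_i:\Xi\to\End(F_i)\otimes\U(\g_0)$.

The complex $\mathcal P_\bullet\otimes_{\U(\g_0)}\sigma$ consists of direct summands of the $(\g_0,K)$-modules $F_i\otimes\sigma$, and its homology is $V_\sigma$. For $x\in\Xi$ and $\vphi\in\cH_0$, the operators $A_i(x)\vphi$ form a chain map of finite rank which induces $ax\vphi$. By the Hopf trace formula,
\[
	\str_{V_\sigma}(ax\vphi)=\sum\nolimits_i(-1)^i\str_{F_i\otimes\sigma}(A_i(x)\vphi)\ .
\]
A tensor $A\otimes u$ contributes the distribution $\str_{F_i}(Ag)\cdot\tr_\sigma(ug)$. This is an algebraic differential operator applied to $\theta_\sigma$, and it depends equivariantly on $A\otimes u$.
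\end{proof}

For $a\in R'$, put $P_a=\sum_{w\in W/W_0}\eta(w)\,e^{ws_0}(wa)\in\cD'$.

\begin{Lem}\label{lem:verma}
There is $\Psi\in(\Xi^*)^\bH\otimes\cD'_{\mathrm{reg}}$ such that $\Psi(1)=D_1$ and $\rad(\tau_a)=\Psi P_a$ for all $a\in R'$. Its components lie in $\cD'_{\mathrm{reg}}h_\beta+\cD'_{\mathrm{reg}}(1-e^\beta)$ for every isotropic root $\beta$.
\end{Lem}

\begin{proof}
Let $\mathfrak l\oplus\mathfrak u$ be a parabolic subalgebra of $\g$, and $\bar{\mathfrak u}$ the opposite nilradical. The module induced from an $\mathfrak l$-module $V$ is $S(\bar{\mathfrak u})\otimes V$. Any $x\in\U(\g)$ acts on it by a polynomial differential operator with coefficients in $\U(\mathfrak l)$, which is independent of $V$. For $t\in\bH$, the formal supertrace over $S(\bar{\mathfrak u})$ of such an operator composed with $t$ is computed one variable at a time. An even variable gives derivatives of a geometric series, and an odd variable gives a Laurent polynomial. Hence
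\begin{equation}\label{eq:partial}
	\str_{S(\bar{\mathfrak u})\otimes V}(xt)=\str_V(y(t)t)\ ,
\end{equation}
where $y\in\U(\mathfrak l)^\h\otimes\cplxs[\bH_{\mathrm{reg}}]$ depends only on $x$.

Take $\mathfrak l=\h$ first. For a Borel subalgebra $\mathfrak b$, let $M_{\mathfrak b}(\lambda)$ be the Verma module of highest weight $\lambda-\rho_{\mathfrak b}$. By \eqref{eq:partial}, there are $\Psi_{\mathfrak b}(x)\in\cD'_{\mathrm{reg}}$ with
\[
	D_0(t)\str_{M_{\mathfrak b}(\lambda)}(xt)=(\Psi_{\mathfrak b}(x)e^\lambda)(t)\ .
\]
Let $\Psi$ be $\Psi_{\mathfrak b}$ for the fixed positive system. Then $\Psi(1)=D_1$.

Consider the Grothendieck group of highest weight modules for $\mathfrak b$, in which change of parity is multiplication by $-1$. Its elements are determined by their supercharacters. So by \eqref{eq:kac}, a typical finite-dimensional $L(\lambda)$ has the class $\pm\sum_w\sgn'(w)[M_{\mathfrak b}(w\lambda)]$. The sign depends only on $\mathfrak b$, and it is $+$ for the fixed system. The supertrace of $xt$ is additive on this group. Apply Lemma \ref{lem:transfer} to $L_0(\nu)$ and use \ref{par:bimod}. For generic $\nu$, this gives
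\begin{align*}
	\rad(\tau_a)\sum_w\sgn(w)e^{w\nu}&=\pm\sum_{v\in W/W_0}\eta(v)(va)(\nu)\sum_w\sgn'(w)\Psi_{\mathfrak b}e^{w(\nu+vs_0)}\\
	&=\pm\Psi_{\mathfrak b}P_a\sum_w\sgn(w)e^{w\nu}\ .
\end{align*}
After clearing denominators, the exponents belonging to different $w$ are distinct when $\nu$ is far from the walls. The generic $\nu$ are Zariski dense, so $\rad(\tau_a)=\pm\Psi_{\mathfrak b}P_a$. In particular, $\Psi_{\mathfrak b}=\pm\Psi$, since $\cD_{\mathrm{reg}}$ has no zero divisors.

Given $\beta$, choose $\mathfrak b$ for which $\beta$ is simple, and take $\mathfrak l=\h\oplus\cplxs x_\beta\oplus\cplxs x_{-\beta}$. Then $M_{\mathfrak b}(\lambda)$ is induced from a module $V$ of dimension $1|1$, with weights $\lambda-\rho_{\mathfrak b}$ and $\lambda-\rho_{\mathfrak b}-\beta$. We have $\U(\mathfrak l)^\h=S(\h)\oplus S(\h)x_\beta x_{-\beta}$, and we may assume $[x_\beta,x_{-\beta}]=h_\beta$. Since $(\rho_{\mathfrak b},\beta)=0$, we find for $p\in S(\h)$ that
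\[
	\str_V(pt)=\bigl(pe^{-\rho_{\mathfrak b}}(1-e^{-\beta})\bigr)e^\lambda\quad\text{and}\quad\str_V(px_\beta x_{-\beta}t)=\bigl(pe^{-\rho_{\mathfrak b}}h_\beta\bigr)e^\lambda\ .
\]
With \eqref{eq:partial}, this proves the last assertion.
\end{proof}

\begin{Lem}\label{lem:coord}
There are admissible $Y_j\in\cD'$ such that $\kappa_j^*(\tau_a)=Y_jP_a$ for all $a\in R'$, and $wY_j=\eta(w)Y_j$ for all $w\in W$.
\end{Lem}

\begin{proof}
Let $Y_j\in\cD'_{\mathrm{reg}}$ be the product of the row vector of $\kappa_j^*$ with $\Psi$. Then $Y_jP_a=\kappa_j^*(\tau_a)\in\cD^W$. Since $wP_1=\eta(w)P_1$, the operator $Y_j$ transforms as stated.

Let $a_i=\sum_{w\in W_0}wg_i$. By \eqref{eq:galois}, $\sum_iP_{a_i}g_i'=e^{s_0}\varpi^d$, so $Y_je^{s_0}\varpi^d\in\cD$. Computing in the skew field of fractions, we see that $Y_j$ is a finite sum $\sum_sp_se^s$ with rational functions $p_s$. Now $P_1$ is a non-zero linear combination of exponentials. Right multiplication by it is therefore injective on finite sums with coefficients in $\Frac S(\h)/S(\h)$. As $Y_jP_1\in\cD$, all $p_s$ are polynomials, and $Y_j\in\cD'$.

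By Lemma \ref{lem:verma}, $D_0^{2i}Y_j\in\mathcal J_\beta$ for some $i$. By \eqref{eq:string}, $\cD'/\mathcal J_\beta$ is a direct sum indexed by $\Lambda'/\ints\beta$. An even root $\alpha$ is not proportional to $\beta$, so left multiplication by $e^\alpha$ permutes the summands without finite orbits. Thus $1-e^\alpha$ acts injectively, and $Y_j\in\mathcal J_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The polynomial $P_1\varpi$ transforms by $\sgn'$, so it is divisible by $\varpi'$. We have $P_1=e^c\prod_j(e^{\gamma_j/2}-e^{-\gamma_j/2})$. Hence the leading term of $P_1\varpi$ is $\pm\prod_j\partial_{\gamma_j}\varpi$. This is non-zero, because the factors of $\varpi$ involving the coordinates $y_j=h_{\gamma_j}$ are multiples of determinants $\det(y_j^{2i-1})$. By degree, $P_1\varpi=c'\varpi'$ with $c'\neq0$.

Fix $f\in\cH$ and put $\vphi_j=\kappa_j^tf\in\cH_0$. Let $m\in\Frac R$ have a denominator bounded away from zero on a large tube. Write $m(\cdot+s_0)=\sum_ia_ic_i$, with $a_i\in R'$ and $c_i\in\Frac R\cap\cA_r$, $r$ large. Then $\Theta_\sigma(mf)=\sum_ic_i(\lambda_\sigma)\theta_\sigma(\tau_{a_i}^tf)$ is absolutely integrable. Moreover, $\sum_i(wa_i)c_i=m(\cdot+ws_0)$, so that
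\[
	\sum\nolimits_iP_{a_i}(\varpi c_i)=m\cdot P_1\varpi=c'\varpi'm\ .
\]
By \eqref{eq:dualbasis} and Lemmas \ref{lem:adjoint} and \ref{lem:coord}, we obtain
\begin{equation}\label{eq:reduction}
	\int\Theta_\sigma(mf)\,d\mu(\sigma)=\frac1{|W|}\sum_{i,j}\Dual{\vphi_j}{Y_jP_{a_i}(\varpi c_i)}=\frac{c'}{|W|}\sum_j\Dual{\vphi_j}{Y_j(\varpi'm)}\ .
\end{equation}
Take $m=m_\zeta$. Since $Y_j$ transforms by $\eta$, all terms of $\varpi'm_\zeta=\sum_w\sgn'(w)wq_\zeta$ contribute equally. Thus $I_f(\zeta)=c'\sum_j\Dual{\vphi_j}{Y_jq_\zeta}$. By Corollary \ref{cor:scalar}, $I_f$ is regularisable, and
\[
	\reg I_f=c'\sum\nolimits_j\Dual{\kappa_j^tf}{Y_jq_0}\ .
\]

The $Y_jq_0$ are polynomials, so this distribution is supported at the identity. Hence $\reg I_f=\delta(uf)$ for some $u\in\U(\g)$. Each $I_f(\zeta)$ is even in $f$ and vanishes for $f\in[\g,\cH]$, being an integral of supertraces. The same is then true of $\reg I_f$, and so $u\in Z(\g)$. It remains to prove that $u$ is a non-zero constant.

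Let $z\in Z(\g)$ and $\vphi\in\cH_0$. By Lemma \ref{lem:verma}, $\tau_a(1)\in\cN^\bG$ has the radial part $D_1P_a$. The computation above, with $m=\hat zm_\zeta$, therefore gives $I_{z\vphi}(\zeta)=c'\Dual\vphi{D_1\hat zq_\zeta}$. The operator $D_1\hat z$ is admissible. So Corollary \ref{cor:scalar} yields the following identity in $R$:
\begin{equation}\label{eq:frobenius}
	E(uz)=\frac{c'}\varpi\,D_1\Bigl(\frac{\hat z\varpi'}T\Bigr)\ .
\end{equation}

Take $z=\Omega^p$. The translates of $\hat\Omega$ are distinct. By Vandermonde's determinant, the right hand side is non-zero for some $p$, and thus $u\neq0$. Next, $\varpi'/T$ has degree $\deg\varpi-N$, and the difference operator $D_1$ lowers the degree of a rational function by at least $N$. Hence
\begin{equation}\label{eq:degree}
	\deg E(u\Omega^p)\leq2p-2N\quad\text{for all }p\ .
\end{equation}

Let $e$ be the degree of $u$ and $\bar u\in S^e(\g)^\g$ its symbol. Its component $\bar u_0$ in $S^e(\g_0)$ is non-zero, since Chevalley restriction is injective \cite{Ser}. The symbol of $\Omega$ is $\Omega_0+\Omega_1$, with $\Omega_0\in S^2(\g_0)$, $\Omega_1\in\bigwedge^2\g_1$, and $\Omega_1^N\neq0$. The part of degree $e+2p-2N$ of $E(u\Omega^p)$ is
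\[
	\Omega_0^{p-N}\sum_{j=0}^N\binom pj\,\Omega_0^{N-j}\,[\bar u\,\Omega_1^j]\ ,
\]
where the bracket is the coefficient of the top exterior power. The sum is a polynomial in $p$ with the leading coefficient $\bar u_0[\Omega_1^N]/N!\neq0$. So it is non-zero for large $p$, and \eqref{eq:degree} forces $e=0$.

The theorem follows, with $C=u^{-1}$. By \eqref{eq:frobenius}, this constant is independent of $G_0$ and $\omega$.
\end{proof}

\section{Applications}

\subsection{Parseval's formula and the typical spectrum}

In this subsection, $\omega$ is non-resonant. The pairing $\delta(f_1*f_2)$ is the Berezin integral of $f_1(g)f_2(g^{-1})$ over $G/Z$, so it is non-degenerate on $\cH$. Theorem \ref{th:main} thus has the following consequence.

\begin{Cor}
For $f_1,f_2\in\cH$,
\[
	\delta(f_1*f_2)=C\cdot\reg\int\Theta_\sigma(m_\zeta f_1*f_2)\,d\mu(\sigma)\ .
\]
In particular, an element of $\cH$ which acts by zero on $V_\sigma$ for all tempered $\sigma$ is zero.
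\end{Cor}

On each series, choose a small generic $\xi\in\fa^*$. By non-resonance, $T$ is bounded away from zero on $\lambda_\sigma+Ws_0$ for $\nu\in\xi+i\fa^*$. Integrating over these contours, we obtain an invariant functional
\[
	\delta_{\mathrm{typ}}(f)=C\int\Theta_\sigma(T^{-1}f)\,d\mu(\sigma)\ ,
\]
which involves only typical supermodules. The rest of $\delta$ is atypical, in the following sense.

\begin{Cor}
If $z\in Z(\g)$ and $T$ divides $\hat z$, then $\delta-\delta_{\mathrm{typ}}$ vanishes on $z\cH$.
\end{Cor}

\begin{proof}
Write $\hat z=Tp$ with $p\in R$. By \eqref{eq:reduction}, $I_{zf}(\zeta)=c'\sum_j\Dual{\vphi_j}{Y_j\hat zq_\zeta}$, and the $Y_j\hat z$ are admissible. By Corollary \ref{cor:scalar} and \eqref{eq:reduction} again, $\delta(zf)=C\int\Theta_\sigma(pf)\,d\mu(\sigma)$. The integrand is holomorphic near $i\fa^*$, so the contours may be shifted by $\xi$.
\end{proof}

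\subsection{General linear supergroups}

Let $G=\GL(m|n,\mathbb K)$, where $\mathbb K$ is $\reals$, $\cplxs$, or $\mathbb H$, and use the supertrace form. Let $\g_+\subset\g_1$ be the upper triangular part, and $\Delta_1^+$ the set of its roots. The Kac module of $\sigma$ is
\[
	\Kac(\sigma)=\U(\g)\otimes_{\U(\g_0\oplus\g_+)}\sigma\ .
\]
Let $e^\chi$ be the positive character of the factor $\GL(m,\mathbb K)$ such that $(\chi,\beta)=1$ for all $\beta\in\Delta_1^+$. For $\mathbb K=\reals$, it is $|\det|$.

\begin{Cor}\label{cor:gl}
For $f\in\cH$ and all sufficiently large real $s$,
\[
	\delta(f)=C\int\frac{\str_{\Kac(\sigma\otimes e^{s\chi})}(f)}{\prod_{\beta\in\Delta_1^+}\bigl((\lambda_\sigma-\rho_1,\beta)+s\bigr)}\,d\mu(\sigma)\ ,
\]
and the integral converges absolutely.
\end{Cor}

\begin{proof}
Since $\chi$ vanishes on $\fk$ but on no $h_\beta$, there is no resonance. Take $s_0=-\rho_1$ and $\beta_i\in\Delta_1^+$. The bimodule $\U(\g)/\U(\g)\g_+$ is free over $\U(\g_0)$. So the proof of Lemma \ref{lem:transfer} gives an element of $M$ which sends $\theta_\sigma$ to the supercharacter of $\Kac(\sigma)$. For generic $\nu$, $\Kac(L_0(\nu))=L(\nu+s_0)$. Hence this element has the same radial part as $\tau_1$, and $\Theta_\sigma$ is the supercharacter of $\Kac(\sigma)$ for every $\sigma$.

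For every series, $\chi\in\fa^*$, and the density \eqref{eq:density} is invariant under translation by $\chi$. So we may shift the contours in $I_f(\zeta)$ by $s\chi$, with $s>0$. For large $s$, the shifted integral is holomorphic on the region where all $\re\zeta_i>-1$. Now put $\zeta=0$.
\end{proof}

\begin{Rem}\label{rem:gl11}
Let $\g=\mathfrak{gl}(1|1)$ and $G_0=\mathrm U(1)\times\reals_{>0}$. Characters are pairs $(x,y)\in\ints\times\cplxs$, the positive root is $\beta=(1,-1)$, and $h_\beta=x+y$. An even $f\in\cH$ has the form $\vphi+x_\beta x_{-\beta}\psi$, and we normalise $\delta(f)=\psi(1)$. Then
\[
	\str_{\Kac(x,y)}(f)=\hat\vphi(x,y)-\hat\vphi(x-1,y+1)+(x+y)\hat\psi(x,y)\ .
\]
The regularisation keeps all poles $y=-x$ to the left of the contour. If we move the contour to $\re y=-\frac12$, the residues for $x\leq0$ telescope to $\hat\vphi(0,0)$. Thus
\[
	\delta(f)=\sum_{x\in\ints}\frac1{2\pi i}\int_{\re y=-1/2}\frac{\str_{\Kac(x,y)}(f)}{x+y}\,dy+\int_Gf\ .
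\]
The last term is the supercharacter of the trivial representation.
\end{Rem}

\subsection{Real forms and resonances}

\begin{Prop}\label{prop:forms}
Let $\mathfrak s$ be one of the superalgebras \eqref{eq:list}.
\begin{enumerate}
	\item If $G$ is a complex supergroup with Lie superalgebra $\mathfrak s$, regarded as a real one, then no character is resonant.
	\item Let $G$ correspond to a real form of $\mathfrak s$, other than the form of $F(4)$ with even part $\mathfrak{su}(2)\oplus\mathfrak{so}(1,6)$, and let $G_0$ be simply connected. Then there is a homomorphism $\vartheta:K\to\reals$ such that for every $\omega$, the character $\omega_t=\omega e^{it\vartheta}$ is non-resonant for all but countably many $t\in\reals$. In particular, almost every character of $Z$ is non-resonant.
\end{enumerate}
\end{Prop}

\begin{proof}
(1). Complex conjugation exchanges the two summands of $\g=\mathfrak s\oplus\mathfrak s$, and it acts by $-1$ on $i\ft$. Each $h_\beta$ lies in one summand, so $h_\beta\notin i\ft$.

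(2). There is a semisimple $J\in\g_0$ which commutes with $\fk$ and acts invertibly on $\g_1$. For $\mathfrak{gl}$ and $\mathfrak{sl}$, take the grading element. In the other cases, by the classification \cite{Par}, the even part of the real form has an ideal $\mathfrak{sp}(2n,\reals)$, $\mathfrak{so}^*(2m)$, or $\mathfrak{so}(2,5)$. This ideal acts on $\g_1$ by a multiple of its standard representation in the first two cases, and of its spin representation in the third. Take for $J$ the element which defines its Hermitian structure.

Suppose $h_\beta\in i\ft$. Then $J$ and $h_\beta$ commute, so an element of $\bG$ fixing $h_\beta$ conjugates $J$ into $\h$. Thus $(J,h_\beta)$ is an eigenvalue of $J$ on $\g_1$, and it is non-zero. The functional $(J,\cdot)$ is a character of $\fk$, and there are finitely many $h_\beta$ to consider up to conjugacy by $K$. So a generic real combination $d\vartheta$ of its real and imaginary parts vanishes on none of them. It integrates to $K$, which is simply connected.

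The group $\exp\ft$ is compact modulo $Z$. So for the series belonging to $\omega_t$, the parameters $\lambda_\ft-it\,d\vartheta|_\ft$ lie in a countable set independent of $t$. Since $(\Lambda',\beta)$ is countable, resonance occurs for countably many $t$ only. The last assertion follows by Fubini's theorem.
\end{proof}

\begin{Rem}
In case (2), the theorem also gives an inversion formula for resonant $\omega$. Extend $\vartheta$ to $G_0$ by means of the Cartan decomposition, $\vartheta(k\exp X)=\vartheta(k)$. Multiply the components of $f\in\Xi\otimes\cH_0$ by $e^{-it\vartheta}$. The result $f_t$ belongs to the character $\omega_t$, and $\delta(f)=\delta(f_t)=C\cdot\reg I_{f_t}$ whenever $\omega_t$ is non-resonant. The next proposition shows that one has to leave the character $\omega$.
\end{Rem}

\begin{Prop}\label{prop:fail}
Let the real form be as in Proposition \ref{prop:forms} (2), and let $G_0\subset\bG$ be connected, with a compact Cartan subgroup. Assume that $\g$ has an isotropic root, and that the form is rational on $\Lambda$. Then there is $f\in\cH$ with $\delta(f)\neq0$ on which the supercharacter of every Harish-Chandra supermodule of $G$ vanishes.
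\end{Prop}

\begin{proof}
Equation \eqref{eq:frobenius} does not involve $G_0$ or $\omega$. So it is valid here, by Proposition \ref{prop:forms}. Let $\beta$ be isotropic. The coset $\Lambda+\rho$ meets the rational hyperplane $\beta^\perp$, as one sees by making $\beta$ simple. Choose $\lambda$ in the intersection and far from the walls of $W$. Then $\nu=\lambda+\rho_1$ is the infinitesimal character of a discrete series representation of $G_0$. Let $\vphi\in\cH_0$ be a pseudo-coefficient of it \cite{CD}. Thus $\vphi$ has trace $1$ in this representation, and trace $0$ in every other standard representation.

Let $\Sigma$ be as in \ref{par:bimod} for trivial $F$. The points of $\nu+\Sigma$ lie in one open chamber. So there is $p\in R$ which is $1$ at $\lambda$ and vanishes at the other points of $\nu+\Sigma$. Define $z\in Z(\g)$ by $\hat z=Tp$, and let $f=z\vphi$. By \eqref{eq:frobenius}, $E(z)(\nu)$ is a non-zero multiple of $\varpi'(\lambda)/\varpi(\nu)$. The Plancherel formula for $G_0$ now shows that $\delta(f)=(E(z)\vphi)(1)\neq0$.

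Let $V$ be a simple Harish-Chandra supermodule. Then $z$ acts on $V$ by a scalar. If $\str_V(\vphi)\neq0$, then $V$ has a $\g_0$-submodule with infinitesimal character $\nu$, and $V$ is a quotient of the module induced from it. Since $\hat z$ vanishes on $\nu+\Sigma$, the scalar is zero by \eqref{eq:charpoly}. In either case, $\str_V(f)=0$.
\end{proof}

\end{document}
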